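# Derived Quot schemes of almost complex manifolds

Claude

*Autonomous unpublished manuscript*

## Introduction

**(0.1)** Derived moduli spaces were proposed in [Kon] and [CK] as a substitute, inside algebraic geometry, for the deformation of a complex structure to a generic almost complex one. For maps from curves both methods are available. For sheaves only the first is: a general almost complex manifold has no non-constant local holomorphic functions, and so no Quot scheme in the usual sense. One may ask whether the derived Quot scheme is nevertheless an object of almost complex geometry. The question has two parts.

**(A)** Can it be defined when the almost complex structure $J$ is not integrable?

**(B)** How does it change when $J$ is deformed?

**(0.2)** For the classical Hilbert scheme of points in real dimension four, Voisin [Vo] answered both questions. She constructed a smooth manifold whose diffeomorphism type depends only on the deformation class of $J$.

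Her result concerns a case where the Hilbert scheme is smooth. In higher dimensions it is singular, and eventually satisfies Murphy's law up to retraction [Je]. The derived Quot scheme then has tangent cohomology beyond degree one, so it is not the zero locus of a section of a vector bundle.

**(0.3)** In this paper we answer (A) and (B) for quotients of finite length, in every dimension and rank, keeping the singularities, the nilpotents and the derived structure.

Let $X$ be a compact smooth manifold of dimension $2d>0$, let $J$ be an almost complex structure on $X$, and let $F$ be a complex vector bundle of rank $r\geq 1$. For each $n\geq 1$ we construct a compact derived $C^\infty$-scheme $RQuot_n(X,J,F)$ with the following properties.

(0.3.1) It is locally equivalent to the derived Quot scheme of length $n$ quotients of $\mathcal O^r$ on $\mathbb C^d$.

(0.3.2) Up to equivalence, it depends only on the homotopy class of $J$ and the topological type of $F$.

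(0.3.3) If $X$ is projective and $F$ is algebraic, it is the derived Quot scheme of $F$, regarded as a smooth object. For any compact complex manifold and holomorphic bundle, its truncation is the Douady space of length $n$ quotients.

In particular, *two compact complex manifolds which are diffeomorphic, with homotopic almost complex structures, have diffeomorphic Hilbert schemes of points*. Here a diffeomorphism of singular spaces means an isomorphism of $C^\infty$-schemes. The two manifolds need not be deformation equivalent.

**(0.4)** The result is limited to quotients of finite length, and (0.3.2) is false for general Hilbert polynomials, see (4.3). We do not construct moduli spaces of curves or bundles on almost complex manifolds. Nor do we treat the Donaldson–Thomas obstruction theory of a threefold, which comes from a different derived structure. The equivalences we obtain are neither holomorphic nor canonical.

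**(0.5)** Section 1 contains the facts about singular smooth spaces that we need. They include a form of Ehresmann's theorem and a $C^1$-approximation theorem on symmetric products.

In Section 2 we embed $X$ in an affine variety $W$, transversally to a complex subbundle of $TW$. We show that near any $n$ points $X$ can be modelled by an algebraic subvariety of $W$, and that the suitable equations for it form a convex set.

In Section 3 these subvarieties are put into one algebraic family. Our space is cut out of the relative derived Quot scheme of this family by a smooth equation, which says that the subvariety is the one assigned to the support of the quotient. Section 4 contains the main theorem and its consequences.

**(0.6)** The idea of letting an auxiliary complex structure depend on the 0-cycle is due to Voisin [Vo], and was developed further by Grivaux [Gri]. For length two in any dimension there is an elementary construction, used recently by Liu, Xia and Xu [LXX, §3.1]. J. Li [Li] proved a related numerical statement: the degree zero Donaldson–Thomas invariants of a compact complex threefold depend only on its Chern numbers. Our presentations of almost complex structures are a weak form of the transverse algebraic embeddings of Demailly and Gaussier [DG].

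## 1. Quot schemes as smooth spaces

**(1.1) Conventions.** We treat two settings at once.

In the *algebraic setting*, varieties are smooth and quasi-projective over $\mathbb C$, and a *space* is a derived $C^\infty$-scheme [Sp], [St].

In the *analytic setting*, a variety is a complex manifold, "affine" means Stein, "regular" means holomorphic, and a smooth morphism is a submersion. A *space* is then an ordinary $C^\infty$-scheme [Joy], and fibre products are the ordinary ones.

All spaces are Hausdorff, second countable and locally of finite type. The last condition means that locally there is a morphism to an open ball in $\mathbb R^L$ which is a closed embedding on truncations. We use the following standard facts.

(S1) Fibre products exist, and morphisms can be glued over open covers.

(S2) There are partitions of unity. Every section of $\pi_0\mathcal O$ is induced by a morphism to $\mathbb R$, unique up to homotopy.

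(S3) Passing to real and imaginary parts of coordinates and equations defines a functor $M\mapsto M^\infty$ to spaces. Its source is the category of derived $\mathbb C$-schemes locally almost of finite presentation, respectively of complex analytic spaces. It preserves fibre products and truncations, and takes étale morphisms to local equivalences.

A *local equivalence* is a morphism which is locally an open embedding. If it is injective on a compact subset, it is an open embedding near that subset.

**(1.1.1) Lemma.** *Let $Z$ be a space and $f$ a morphism from an open subset of $Z\times\mathbb R^k$ to $\mathbb R^k$. Suppose that $v\mapsto f(z,v)$ has invertible derivative at $v_0$. Then $(\mathrm{pr}_Z,f)$ is a local equivalence at $(z,v_0)$. In particular, if $f(z,v_0)=0$, then $f^{-1}(0)\to Z$ is a local equivalence at this point.*

*Proof.* Embed $Z$ locally in $\mathbb R^L$. Near $(z,v_0)$, the morphism $f$ is homotopic to the pullback of a smooth map on $\mathbb R^L\times\mathbb R^k$. Apply the inverse function theorem to that map and pull back to $Z$. ∎

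**(1.2) Ehresmann's theorem.**

**(1.2.1) Proposition.** *Let $t:M\to\mathbb R$ be a proper morphism of spaces. Suppose that $M$ is covered by open sets equivalent over $\mathbb R$ to products $Z\times I$, with $I$ an open interval. Then $t$ is trivial over a neighbourhood of each point of $\mathbb R$. In particular, all its fibres are equivalent.*

*Proof.* Consider the fibre $M_0$. Cover it by finitely many charts $Z_\alpha\times I_\alpha$, with $Z_\alpha$ closed in a ball $B_\alpha$. Choose compactly supported smooth functions $\chi_\alpha\geq0$ on $B_\alpha\times I_\alpha$ whose sum is positive on $M_0$.

Let $U$ be a small interval around $0$. The formula
$$(y,t,u)\longmapsto (y,\ t+u\chi_\alpha(y,t),\ u)$$
defines a diffeomorphism of $B_\alpha\times I_\alpha\times U$. It induces an automorphism of $Z_\alpha\times I_\alpha\times U$ which is the identity off the support of $\chi_\alpha$. So it extends by the identity to an automorphism $\Phi_\alpha$ of $M\times U$.

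Let $\Phi$ be the composite of the $\Phi_\alpha$, and put $f=t\circ\mathrm{pr}_M\circ\Phi$. Each $\Phi_\alpha$ is the identity for $u=0$. Hence the chain rule gives $\partial f/\partial u=\sum\chi_\alpha>0$ at the points of $M_0\times0$. By (1.1.1), the projection $f^{-1}(0)\to M$ is a local equivalence at these points.

But $\Phi$ identifies $f^{-1}(0)$ with $M_0\times U$. We obtain a morphism $\Psi:M_0\times U\to M$ which, along $M_0\times 0$, is a local equivalence and is the identity on points. There $\partial(t\Psi)/\partial u=-\sum\chi_\alpha\neq0$. By (1.1.1) again,
$$(\mathrm{pr}_{M_0},t\Psi):M_0\times U\to M_0\times\mathbb R$$
is a local equivalence along $M_0\times0$.

Both morphisms are open embeddings near the compact set $M_0\times0$, and they are compatible with the maps to $\mathbb R$. By properness, their images contain all fibres close to the zero fibre. ∎

**(1.3) Relative Quot spaces.** Let $Y\to P$ be a smooth morphism of varieties of relative dimension $d$, and let $E$ be a vector bundle of rank $r$ on $Y$.

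In the algebraic setting, $RQuot_n(Y/P,E)$ denotes the derived scheme representing the derived functor of length $n$ quotients of $E$ on the fibres. See [Ad], [MPR] for representability, and [BKS] for the relation with the dg-manifolds of [CK]. Its truncation is the Quot scheme. Its relative tangent complex at a quotient $G$ with kernel $K$ is $R\mathrm{Hom}(K,G)$. We put
$$Q(Y/P)=RQuot_n(Y/P,E)^\infty .$$
In the analytic setting we use the relative Douady space in place of $RQuot_n$. The properties we need are these.

(Q1) The formation of $Q(Y/P)$ commutes with base change in $P$.

(Q2) The support cycle defines a proper morphism $h$ from the truncation of $Q(Y/P)$ to $\mathrm{Sym}^n(Y/P)^\infty$.

(Q3) Let $g:Y'\to Y$ be étale over $P$, and equip $Y'$ with $g^*E$. Consider the points of $Q(Y'/P)$ whose support is mapped injectively by $g$. Near them, direct image defines a local equivalence to $Q(Y/P)$, compatible with $h$.

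For (Q3), note that $g$ identifies the formal neighbourhoods of the two supports, and hence the two deformation problems.

**(1.4) Smooth functions on finite quotients.** Let a finite group $\Gamma$ act holomorphically on a complex manifold $M$. A *smooth function on $M/\Gamma$* means a function on the $C^\infty$-scheme $(M/\Gamma)^\infty$. Locally it is a $C^\infty$-function of finitely many invariant holomorphic functions.

Not every invariant $C^\infty$-function on $M$ arises in this way. An example is $|u|^2$ on $\mathbb C/\{\pm1\}$. This matters because only smooth functions on the symmetric product can be pulled back by $h$ to functions on the Quot space.

**(1.4.1) Lemma.** *Let $\Omega\subset M\times\mathbb R^p$ be an invariant open set, with $\Gamma$ acting trivially on $\mathbb R^p$. Every invariant $C^\infty$-function $\varphi$ on $\Omega$ can be approximated, in the Whitney $C^1$-topology, by pullbacks of smooth functions on $\Omega/\Gamma$.*

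*Proof.* By (S2) the assertion is local on $\Omega/\Gamma$. We use induction on $|\Gamma|$.

Replace $\Gamma$ by the stabilizer of a point and linearize the action holomorphically. We get coordinates $(c,u)$, where $\Gamma$ acts trivially on $c$, and $u$ lies in a representation without invariants. If this representation is zero, there is nothing to prove.

Otherwise put $\psi=\varphi(c,u)-\varphi(c,0)$. The derivative of $\psi$ in $u$ at $u=0$ is an invariant real linear form, so it vanishes. Thus $\psi=O(|u|^2)$ and $d\psi=O(|u|)$. Take an invariant norm, and a cutoff function $\chi$ equal to $1$ near $0$. The functions
$$\varphi(c,0)+\bigl(1-\chi(|u|/\varepsilon)\bigr)\psi$$
converge to $\varphi$ in $C^1$ on compact sets as $\varepsilon\to0$.

The first summand is smooth on the quotient. The second vanishes near $u=0$, and all points with $u\ne0$ have smaller stabilizers. So the second summand can be approximated by the induction hypothesis. ∎

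## 2. Presentations of almost complex manifolds

From now on $X$ is a compact smooth manifold of dimension $2d$.

**(2.1) Presentations.**

**(2.1.1) Definition.** A *presentation* $\mathfrak p=(W,N,E,\iota,\phi)$ consists of:

- a variety $W$ with regular vector bundles $N$ and $E$, where either $W$ is affine or $N=0$;
- a smooth embedding $\iota:X\to W$;
- a smooth complex-linear map $\phi:\iota^*N\to\iota^*TW$ such that
$$d\iota\oplus\phi:\ TX\oplus\iota^*N\longrightarrow\iota^*TW$$
is an isomorphism of real bundles.

The identification $TX=\iota^*TW/\phi(\iota^*N)$ gives an almost complex structure $J$ on $X$. We put $F=\iota^*E$ and say that $\mathfrak p$ presents $(J,F)$. The projection $p:\iota^*TW\to(TX,J)$ is complex-linear and satisfies $p\circ d\iota=\mathrm{id}$.

If $X$ is itself a variety and $F$ is regular, we have the *trivial presentation* $(X,0,F,\mathrm{id},0)$.

Fix an embedding $X\subset\mathbb R^m\subset\mathbb A^m$, and let $q$ be the orthogonal projection of $X\times\mathbb R^m$ onto $TX$. For any $J$ define
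$$p^J:X\times\mathbb C^m\to TX,\qquad p^J(u+iv)=q(u)+Jq(v).$$
This map is complex-linear for $J$, and is the identity on $TX$.

**(2.1.2) Proposition.** *Every pair $(J,F)$ has an algebraic presentation with $W$ affine.*

*Proof.* The idempotent matrices of a given size and rank form a smooth affine variety, which carries a tautological bundle. Choose two such varieties $G,G'$, with tautological bundles $\mathcal T,\mathcal T'$, and smooth maps $X\to G$, $X\to G'$ classifying $\ker p^J$ and $F$. Put
$$W=\mathbb A^m\times G\times G',\qquad N=\mathcal T\oplus TG\oplus TG',\qquad E=\mathcal T'.$$
Let $\iota$ be the product of the three maps. Let $\phi$ be the inclusion of $\ker p^J\oplus TG\oplus TG'$ in $\iota^*TW$. ∎

**(2.2) Comparison of presentations.** A *homotopy* of presentations is a smooth family $(\iota_t,\phi_t)$ with $W,N,E$ fixed.

Let $\pi:\widetilde W\to W$ be a smooth morphism with $\widetilde W$ affine, and let $\tilde\iota:X\to\widetilde W$ be a smooth lift of $\iota$. Put
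$$\widetilde N=\pi^*N\oplus T_\pi,\qquad \widetilde E=\pi^*E .$$
Define $\tilde\phi$ as the sum of a complex-linear lift of $\phi$ and the inclusion of the relative tangent bundle $T_\pi$. This is again a presentation of $(J,F)$, which we call a *stabilization* of $\mathfrak p$. Restriction to an affine open neighbourhood of $\iota(X)$ is a special case.

**(2.2.1) Proposition.** *Let $\mathfrak p_0,\mathfrak p_1$ present $(J_0,F_0)$ and $(J_1,F_1)$. Suppose that $J_0$ is homotopic to $J_1$ and $F_0\simeq F_1$. Then $\mathfrak p_0$ and $\mathfrak p_1$ are connected by a chain of homotopies, isomorphisms, stabilizations and inverses of stabilizations.*

*Proof.* If $N=0$, then $\iota$ identifies $X$ with a compact component, or union of components, of $W$. Such a presentation has an affine stabilization. In the algebraic setting take Jouanolou's affine bundle over $X$ [Jou], which has a smooth section. In the analytic setting take a Stein neighbourhood of the diagonal in $X\times\overline X$ [Gra]. So we may assume that $W_0$ and $W_1$ are affine.

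Stabilize both presentations to $W=W_0\times W_1\times\mathbb A^m$, with the product embedding $\iota$. Keep the notation $N_i,E_i,\phi_i,p_i$ for the stabilized data.

For fixed $J$, the $J$-linear maps $p:\iota^*TW\to TX$ with $p\circ d\iota=\mathrm{id}$ form a convex set. It contains $p^J$, applied to the last factor. So we can join $p_0$ to $p^{J_0}$, follow $p^{J_t}$ to $p^{J_1}$, and join this to $p_1$.

The kernels along this path form a complex vector bundle on $X\times[0,1]$. Trivializing it in the second direction, we obtain a homotopy from $\phi_0$ to $\phi_1\circ\theta$, where $\theta:\iota^*N_0\to\iota^*N_1$ is a smooth isomorphism.

Regular sections of any vector bundle on $W$ are dense among its continuous sections over $\iota(X)$. Indeed, finitely many regular sections generate the bundle along $\iota(X)$, and polynomials on $\mathbb A^m$ are dense in $C(X,\mathbb C)$ by the Stone–Weierstrass theorem. After a further homotopy we may therefore assume that $\theta$ comes from a regular map $N_0\to N_1$. In the same way there is a regular map $E_0\to E_1$ which is invertible along $\iota(X)$.

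The locus where both maps are invertible is the complement of a divisor, so it is affine. On it the two presentations are isomorphic. ∎

**(2.3) Tubes and slices.** A *tube* for $\mathfrak p$ consists of:

- an open embedding $e$ in $W$ of a neighbourhood of the zero section of $\iota^*N$, equal to $\iota$ on the zero section and with vertical derivative $\phi$ there;
- a trivialization of $e^*N$ along the fibres, equal to the identity on the zero section;
- a continuous family of norms on the fibres $N_x$ of $\iota^*N$.

Tubes exist, and any two are homotopic after shrinking their domains. We write $\rho$ for the projection of the image of $e$ to $X$, and $D_x(\eta)\subset N_x$ for the closed ball of radius $\eta$.

A regular section $s\in\Gamma(W,N)$ restricts, through the tube, to a map $s_x:D_x(\eta)\to N_x$. We call $s$ a *slice at $x$*, of radius $\eta$, if
$$|s_x(0)|<\eta/2,\qquad \|Ds_x-\mathrm{id}\|<1/2\ \text{ on }D_x(\eta). \tag{2.3.1}$$
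This condition is convex in $s$ and open in $(s,x)$.

If it holds, $u\mapsto u-s_x(u)$ is a contraction of $D_x(\eta)$ into its interior. So $s$ has exactly one zero $w(s,x)$ on $e(D_x(\eta))$, and this zero is nondegenerate along the fibre. Near $w(s,x)$, the zero locus $Y_s$ of $s$ is therefore a smooth $d$-dimensional variety, and $\rho:Y_s\to X$ is a local diffeomorphism.

We call $s$ a slice at a cycle $\sigma\in\mathrm{Sym}^nX$ if it is a slice at every point of $\sigma$.

**(2.4) Existence of slices.** For a fixed cycle it is easy to find a slice of some radius. We need a radius which works while the points collide.

**(2.4.1) Proposition.** *There is $\eta_0>0$ such that for every $\eta\le\eta_0$ and every $\sigma\in\mathrm{Sym}^nX$ there is a slice of radius $\eta$ at $\sigma$. One $\eta_0$ can be chosen for a homotopy of presentations and tubes.*

*Proof.* We may assume that $N\neq0$. By compactness it suffices to treat the cycles near a given one, with support $\{x^a\}$. Since $W$ is affine, we can prescribe 1-jets at the points $\iota(x^a)$. Choose:

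- a regular map $z:W\to\mathbb C^d$ which takes distinct values at these points, and whose differential there has kernel $\phi(N_{x^a})$;
- regular sections $\nu_1,\dots,\nu_k$ of $N$ which form a basis at each of these points;
- a regular section $v$ of $N$ which vanishes at these points, with $dv\circ\phi=\mathrm{id}$ there.

The map $z\circ\iota$ has invertible differential at each $x^a$. Near $\{x^a\}$ write $v\circ\iota=\sum f_j\cdot(\nu_j\circ\iota)$. The $f_j$ vanish at the $x^a$ and are Lipschitz functions of $z\circ\iota$. For $y$ near $\{x^a\}$ put
$$v^y=v-\sum_j f_j(y)\,\nu_j\in\Gamma(W,N).$$
There is a constant $C$ such that, for all $x,y$ in a fixed neighbourhood of $\{x^a\}$,
$$|v^y(\iota x)|\le C\,|z(\iota x)-z(\iota y)|. \tag{2.4.2}$$

Let $\gamma>0$. We can choose a smaller neighbourhood $U$ of $\{x^a\}$ and $\eta_0>0$ such that the following hold on $D_x(\eta)$, for all $x,y\in U$ and $\eta\le\eta_0$:
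$$|z\circ e-z(\iota x)|\le\gamma\eta,\qquad \|D(v^y)_x-\mathrm{id}\|<1/4. \tag{2.4.3}$$
The first inequality holds because the vertical derivative of $z$ vanishes at $\iota(x^a)$. The second holds by the choice of $v$ and because the $f_j(y)$ are small.

Now let $x_1,\dots,x_n\in U$, and put $z_i=z(\iota x_i)$. There is a complex linear form $\ell$ of norm one such that
$$|\mathrm{Re}\,\ell(z_i-z_j)|\ge c\,|z_i-z_j|\quad\text{for all }i,j,$$
where $c>0$ depends only on $n$ and $d$. Indeed, the forms violating one of these inequalities make up a subset of the unit sphere whose measure tends to $0$ with $c$.

Take the closed intervals of radius $\gamma\eta$ around the numbers $\mathrm{Re}\,\ell(z_i)$. Each connected component $I$ of their union has length at most $2n\gamma\eta$. For each $I$, choose one point $y_I$ among the $x_i$ with $\mathrm{Re}\,\ell(z_i)\in I$.

For large $R$, the rectangles $I+\sqrt{-1}\,[-R,R]$ contain the images of all the discs $D_{x_i}(\eta)$ under $\ell\circ z\circ e$. These rectangles are disjoint and their union has connected complement. By Runge's theorem there are polynomials $g_j$ in one variable which are arbitrarily $C^1$-close, on the rectangle of $I$, to the constant $f_j(y_I)$. Put
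$$s=v-\sum_j g_j(\ell\circ z)\,\nu_j .$$

If $\mathrm{Re}\,\ell(z_i)\in I$, then on $D_{x_i}(\eta)$ the section $s$ is arbitrarily $C^1$-close to $v^{y_I}$. By (2.4.2),
$$|v^{y_I}(\iota x_i)|\le 2nC\gamma\eta/c .$$
The constants $C$ and $c$ do not depend on $\gamma$, so we may take $\gamma<c/(8nC)$. Together with (2.4.3), this gives (2.3.1) at every $x_i$.

For a homotopy, apply the same argument near a point of the compact space $\mathrm{Sym}^nX\times[0,1]$. The estimates (2.4.2) and (2.4.3) are uniform for nearby values of the parameter. ∎

We call a radius *small* if slices of this radius, and of every smaller radius, exist at every cycle.

## 3. The Quot space of a presentation

**(3.1) The family of slices.** Fix a presentation, a tube and a small radius. Let $P$ be a finite-dimensional complex vector space with a linear map to $\Gamma(W,N)$. Write $P_\sigma\subset P$ for the open convex set of elements which are slices at $\sigma$.

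By (2.4.1) and compactness, we can choose $P$ so that every $P_\sigma$ is non-empty. We assume this from now on. A partition of unity then gives a symmetric $C^\infty$-map
$$b:X^n\to P,\qquad b(\sigma)\in P_\sigma. \tag{3.1.1}$$

Let $Y\subset P\times W$ be the set of pairs $(s,w)$ such that $s(w)=0$ and $ds$ is surjective at $w$. It is smooth over $P$, of relative dimension $d$, and carries the pullback of $E$.

The points $(s,w(s,x))$, where $s$ is a slice at $x$, form a subset $Y^+\subset Y$ which is open in the classical topology. The map $(s,w)\mapsto(s,\rho(w))$ embeds $Y^+$ as an open submanifold of $P\times X$.

Let $S\subset\mathrm{Sym}^n(Y/P)$ be the open set of cycles supported in $Y^+$. Then $\rho$ gives a homeomorphism
$$S\ \simeq\ \{(s,\sigma)\in P\times\mathrm{Sym}^nX:\ s\in P_\sigma\}. \tag{3.1.2}$$
When the points are ordered, it becomes a diffeomorphism. A smooth function on $S$, in the sense of (1.4), is therefore in particular a $C^\infty$-function of $(s,x_1,\dots,x_n)$. We write $\partial_s$ for the derivative in $s$ with the $x_i$ fixed.

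**(3.2) Selectors.** We would like to impose the equation $s=b(\sigma)$. But $b$ need not be smooth on $S$, so we approximate it.

**(3.2.1) Definition.** A *selector* is a smooth map $\beta:S\to P$ such that:

(i) all the points $(\beta(s,\sigma),\sigma)$ lie in one compact subset of the set (3.1.2);

(ii) $\|\partial_s\beta\|\le1/2$ everywhere, for some norm on $P$.

Since $\partial_sb=0$, Lemma 1.4.1 gives selectors. More precisely, it gives selectors for which $\beta-b$ and $\partial_s\beta$ are uniformly as small as we wish. The selectors for a given norm form a convex set.

**(3.2.2) Definition.** The space $Q_\beta$ is the zero locus of the morphism
$$s-\beta\circ h:\ h^{-1}(S)\longrightarrow P,$$
where $h^{-1}(S)$ is regarded as an open subspace of $Q(Y/P)$.

In the algebraic setting, $\beta\circ h$ is lifted from the truncation by (S2), and the zero locus is the derived one.

**(3.3) The structure of $Q_\beta$.**

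**(3.3.1) Proposition.** *(a) The space $Q_\beta$ is compact. It has a continuous map to $\mathrm{Sym}^nX$ whose fibre over $\sum n_ax_a$, with the $x_a$ distinct, is homeomorphic to the product of the punctual Quot schemes of $\mathcal O^r_{\mathbb C^d}$ of lengths $n_a$.*

*(b) The space $Q_\beta$ is locally equivalent to $Q(\mathbb A^d)$, where $\mathbb A^d$ carries the trivial bundle of rank $r$.*

*Proof.* (a) The map $\beta(\,\cdot\,,\sigma)$ is a contraction of the convex set $P_\sigma$, with relatively compact image. So it has a unique fixed point $s(\sigma)$.

By (3.2.1)(i), the pairs $(s(\sigma),\sigma)$ form a compact subset of $S$. It projects bijectively, hence homeomorphically, onto $\mathrm{Sym}^nX$. The underlying set of $Q_\beta$ is its preimage under the proper map $h$. This gives both assertions.

(b) Consider a point of $Q_\beta$ over $s_0\in P$. Let $w_a$ be the distinct points of its support, and put $x_a=\rho(w_a)$. Choose open subvarieties $Y_a\subset Y$ containing $(s_0,w_a)$, on which $E$ is trivial, with étale maps
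$$(s,z_a):Y_a\to P\times\mathbb A^d .$$
Apply (Q3) to $\coprod Y_a\to Y$ and to $\coprod Y_a\to P\times\coprod_a\mathbb A^d$. With (Q1), this identifies a neighbourhood of our point in $Q(Y/P)$ with a neighbourhood of a point $(s_0,\xi)$ in
$$P\times Z,\qquad Z=Q\Bigl(\coprod\nolimits_a\mathbb A^d\Bigr).$$

We adjust this identification. Let $T_a:P\to\mathbb C^d$ be the derivative at $s_0$ of the map $s\mapsto z_a(w(s,x_a))$. It is real-linear. Translations of the separate copies of $\mathbb A^d$ act on $Z$, so there is an automorphism of $P\times Z$ which, over $s$, translates the $a$-th copy by $T_a(s-s_0)$. Compose the identification with it.

Along $P\times\{\xi\}$, the support now consists of the points $w_a(s)\in Y_s$ determined by
$$z_a(w_a(s))=z_a(w_a)+T_a(s-s_0).$$
So $w_a(s)$ agrees with $w(s,x_a)$ to first order at $s_0$. In other words, $\rho(w_a(s))$ has zero derivative at $s_0$.

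It follows that the derivative of $s-\beta\circ h$ along $P\times\{\xi\}$ at $s_0$ is $\mathrm{id}-\partial_s\beta$. This is invertible. By (1.1.1), the projection $Q_\beta\to Z$ is a local equivalence at our point.

Finally, $Z$ is locally equivalent to $Q(\mathbb A^d)$. To see this, apply (Q3) to a map $\coprod\mathbb A^d\to\mathbb A^d$ given by translations which keep the support points distinct. ∎

**(3.4) Independence of choices.** Below, equivalences are understood to commute with the maps to $\mathrm{Sym}^nX$ up to homotopy.

**(3.4.1) Proposition.** *Up to equivalence, $Q_\beta$ does not depend on the selector, the space $P$, the small radius or the tube. It is also unchanged by a homotopy of presentations.*

*Proof.* We begin with a general observation. Let the presentation, tube and radius depend on $t\in\mathbb R$, and be constant for $t\le0$ and for $t\ge1$. Suppose that slices exist for all $(\sigma,t)$.

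Then one finite-dimensional $P$ serves for all $t$. The sets $S_t$ form an open subset of $\mathrm{Sym}^n(Y/P)\times\mathbb R$. By (1.4.1) there is a smooth family of selectors $\beta_t$, satisfying (3.2.1) uniformly on compact intervals.

For any such family, let $M$ be the zero locus of $s-\beta_t\circ h$ in the corresponding open subspace of $Q(Y/P)\times\mathbb R$. The proof of (3.3.1)(a) shows that $M$ is proper over $\mathbb R$. The proof of (3.3.1)(b), with $Z\times\mathbb R$ in place of $Z$, shows that $M$ is locally equivalent to $Z\times\mathbb R$ over $\mathbb R$.

By (1.2.1), the fibres $M_0$ and $M_1$ are equivalent. The local trivializations also give a homotopy between their maps to $\mathrm{Sym}^nX$. We now apply this observation to each choice.

*The selector.* Two selectors for the same norm are joined by a segment. For two different norms, there is a selector which satisfies (3.2.1)(ii) for both.

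*The space $P$.* Given $P_0$ and $P_1$, put $P=P_0\oplus P_1$. Choose maps $b_i$ as in (3.1.1) with values in $P_i$. Approximate $b_i$ by a selector $\beta_i$ for $P$ which still takes values in $P_i$.

The restriction of $\beta_i$ to the locus $s\in P_i$ is a selector for $P_i$. It defines the same space as $\beta_i$: the $P_{1-i}$-component of the equation $s=\beta_i$ says precisely that $s\in P_i$, and (Q1) applies. The selectors $\beta_0,\beta_1$ for $P$ give equivalent spaces by the previous step.

*The radius.* Two small radii are joined by a path of small radii.

*The tube and the presentation.* A homotopy of presentations can be covered by a homotopy of tubes with prescribed ends, after shrinking the domains. By (2.4.1), one radius is small for all its members. ∎

We write $Q(\mathfrak p)$ for the resulting space.

**(3.5) Stabilization.**

**(3.5.1) Proposition.** *If $\tilde{\mathfrak p}$ is a stabilization of $\mathfrak p$, then $Q(\tilde{\mathfrak p})\simeq Q(\mathfrak p)$.*

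*Proof.* We use the notation of (2.2), and choose a tube for $\mathfrak p$. Since $\pi$ is a submersion, there is a tube for $\tilde{\mathfrak p}$ with
$$\pi(\tilde e(u,u'))=e(u),\qquad u\in\iota^*N,\quad u'\in\tilde\iota^*T_\pi .$$
Take the direct sum trivialization of $\widetilde N$, and the maximum of the norms on the two summands. Choose a radius which is small for both tubes.

With these choices, a section $(\pi^*s,s')$ of $\widetilde N$ is a slice at $x$ if and only if $s$ is a slice at $x$ and
$$|s'_x(0)|<\eta/2,\qquad\|Ds'_x-\mathrm{pr}_2\|<1/2 . \tag{3.5.2}$$
The $T_\pi$-component of any slice for $\tilde{\mathfrak p}$ satisfies (3.5.2).

We may therefore take $\widetilde P=P\oplus P'$, where $P$ is chosen for $\mathfrak p$ and $P'\subset\Gamma(\widetilde W,T_\pi)$. We may also take the selector $\tilde\beta=(\beta,\beta')$. Here $\beta$ is pulled back from a selector for $\mathfrak p$, and $\beta'$ closely approximates a symmetric smooth map $X^n\to P'$ satisfying (3.5.2). Condition (3.2.1)(ii) holds for the maximum norm on $P\oplus P'$.

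The regular map
$$(s,s',\tilde w)\longmapsto\bigl((s,\pi\tilde w),s'\bigr)$$
embeds $\widetilde Y^+$ as an open subset of $Y^+\times P'$. Indeed, it commutes with the open embeddings of both manifolds in $P\times P'\times X$. In particular it is étale there. By (Q1) and (Q3), it identifies $h^{-1}(\widetilde S)$ with an open subspace of $h^{-1}(S)\times P'$.

Thus $Q_{\tilde\beta}$ is the zero locus of $s'-\beta'$ on an open subspace of $Q_\beta\times P'$. At a fixed point of $Q_\beta$, both $s$ and $\sigma$ are fixed, so the derivative along $P'$ is $\mathrm{id}-\partial_{s'}\beta'$. By (1.1.1), the projection $Q_{\tilde\beta}\to Q_\beta$ is a local equivalence.

It is also bijective. For each $\sigma$, the fixed point of $\tilde\beta(\,\cdot\,,\sigma)$ is unique and lies over the fixed point of $\beta(\,\cdot\,,\sigma)$. Over these fixed points, $\pi$ identifies the quotients with the given supports. Hence the projection is an equivalence. ∎

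## 4. Derived Quot schemes of almost complex manifolds

**(4.1) The main theorem.**

**(4.1.1) Definition.** Let $J$ be an almost complex structure and $F$ a complex vector bundle of rank $r$ on $X$. We put
$$RQuot_n(X,J,F)=Q(\mathfrak p),$$
where $\mathfrak p$ is any algebraic presentation of $(J,F)$.

**(4.1.2) Theorem.** *(a) The compact derived $C^\infty$-scheme $RQuot_n(X,J,F)$ is locally equivalent to $RQuot_n(\mathbb A^d,\mathcal O^r)^\infty$. It has a continuous map to $\mathrm{Sym}^nX$ whose fibres are products of punctual Quot schemes.*

*(b) Up to an equivalence which commutes with this map up to homotopy, it depends only on the homotopy class of $J$ and the isomorphism class of the smooth complex bundle $F$.*

*(c) If $(X,J)$ is a smooth projective variety and $F$ is algebraic, then*
$$RQuot_n(X,J,F)\simeq RQuot_n(X,F)^\infty .$$

*(d) If $J$ is integrable and $F$ is holomorphic, then the truncation of $RQuot_n(X,J,F)$ is isomorphic, as a $C^\infty$-scheme, to the Douady space of length $n$ quotients of $F$.*

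*In (c) and (d), the map to $\mathrm{Sym}^nX$ corresponds up to homotopy to the Hilbert–Chow map.*

*Proof.* Presentations exist by (2.1.2), and part (a) is (3.3.1). Part (b), which includes independence of the presentation, follows from (2.2.1), (3.4.1) and (3.5.1).

For (c), use the trivial presentation. We can take $P=0$, so that $Y=X$ and there is no equation to impose.

For (d), regard an algebraic presentation as an analytic one, with the same tube, $P$ and selector. The analytic construction then gives the truncation of the algebraic one. By (2.2.1), (3.4.1) and (3.5.1) in the analytic setting, we may replace this presentation by the trivial one. That gives the Douady space. ∎

**(4.2) Consequences for complex manifolds.**

**(4.2.1) Corollary.** *Let $X,X'$ be compact complex manifolds with holomorphic bundles $F,F'$. Suppose that a diffeomorphism $f:X\to X'$ has the following properties: $f^*J'$ is homotopic to $J$, and $f^*F'\simeq F$ as smooth complex bundles. Then for every $n$*
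$$Quot_n(X,F)\simeq Quot_n(X',F')$$
*as $C^\infty$-schemes. In particular, these spaces are homeomorphic. If $X,X'$ are projective, the derived Quot schemes are equivalent as derived $C^\infty$-schemes.* ∎

Taking $f=\mathrm{id}$, we see that the smooth type of $Quot_n(X,F)$ does not depend on the holomorphic structure of $F$. No connectedness of the moduli of such structures is needed.

For threefolds the hypothesis on $J$ is easy to check.

**(4.2.2) Corollary.** *Let $X,X'$ be simply connected compact complex threefolds, related by an orientation-preserving diffeomorphism which matches their first Chern classes. Then $Hilb^n(X)$ and $Hilb^n(X')$ are isomorphic as $C^\infty$-schemes for all $n$.*

*Proof.* This uses the classification of almost complex structures in dimension six [Wa]. They are the sections, up to homotopy, of a bundle with fibre $SO(6)/U(3)=\mathbb{CP}^3$. This fibre is simply connected, with $\pi_2=\mathbb Z$ and $\pi_i=0$ for $3\le i\le6$.

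So the only obstruction to a homotopy between two structures lies in $H^2(X,\mathbb Z)$. Twice this obstruction is the difference of the first Chern classes. Since $H^2(X,\mathbb Z)$ is torsion-free, the obstruction vanishes. Now apply (4.2.1). ∎

**(4.2.3) Example.** Let $B$ be the Barlow surface and $D$ a del Pezzo surface of degree one. Ruan [Ru] showed that $B\times\mathbb P^1$ and $D\times\mathbb P^1$ are diffeomorphic with matching Chern classes, but are not symplectically deformation equivalent.

The second threefold is Fano, while the first fibres over a surface of general type. By (4.2.2) and (4.1.2), their Hilbert schemes of $n$ points are nevertheless diffeomorphic for all $n$, together with their derived Quot structures.

**(4.3) Other Hilbert polynomials.** The restriction to finite length cannot simply be dropped. On $\mathbb P^2$ consider
$$F_0=\mathcal O\oplus\mathcal O(-2)^3,\qquad F_1=\mathcal O(-3)\oplus\mathcal O(-1)^3 .$$
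The Koszul complex shows that these bundles have the same class in $K$-theory. Since their rank is $4$, they are isomorphic as smooth bundles.

A subsheaf of $F_i$ with the Hilbert polynomial of $\mathcal O$ is torsion-free of rank one with $c_1=c_2=0$, so it is isomorphic to $\mathcal O$. The bundle $F_1$ has no such subsheaf. The bundle $F_0$ has exactly one, and the tangent complex at that point is $R\Gamma(\mathcal O(-2)^3)=0$.

So one derived Quot scheme is empty, and the other is a single reduced point with trivial derived structure. For general Hilbert polynomials, therefore, even the number of points of a finite unobstructed Quot scheme is not determined by $J$ and the topological type of $F$.
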